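\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Tau}{\mathcal{T}}
\newcommand{\TP}{\boldsymbol{P}}
\newcommand{\TQ}{\boldsymbol{Q}}
\newcommand{\Iso}{\boldsymbol{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Ergodicity coefficients for wirings and the\\
non-distillability of isotropic nonlocal boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonlocal box is a stochastic tensor describing the statistics of a Bell
experiment. Two parties who share many copies of a box can wire them together,
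without communication, and sometimes obtain a more nonlocal one. It has long
been conjectured that such distillation is impossible for isotropic boxes, that
is, for Popescu--Rohrlich boxes with white noise. Beigi and Gohari proved this
at and above Tsirelson's bound, leaving open the boxes that quantum mechanics
can realize. We bound wirings of any number of copies by means of norm
estimates for tensor powers. As a result we (a) prove the conjecture in the whole
remaining range, and for its analogues over all finite fields, (b) give an
explicit set of non-distillable nonlocal boxes with nonempty interior among the
binary boxes with uniform marginals, and (c) bound the sensitivity of a wiring
to perturbations of the box, independently of the number of copies. The results
allow shared randomness and arbitrary adaptive orders of use.
\end{abstract}

\noindent\textbf{Key words.} Stochastic tensors, Ergodicity coefficient,
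Nonlocal box, Wiring, Nonlocality distillation, CHSH inequality

\smallskip
\noindent\textbf{AMS subject classifications.} 15B51, 47A80, 81P40, 81P45

\section{Introduction}

Nonlocal correlations are a basic resource of quantum information theory, with
uses in cryptography and in communication complexity \cite{RMP}. In the
simplest setting two separated parties, Alice and Bob, insert bits $x$ and $y$
into a device, called a box, and receive bits $a$ and $b$. They win the CHSH
game if $a+b=xy$ modulo $2$. The isotropic box $\Iso_e$ has uniform marginals
and wins with probability $(1+e)/2$ on every pair of inputs. For $e\geq0$, it
can be simulated with shared randomness exactly when $e\leq 1/2$, and with
entanglement exactly when $e\leq1/\sqrt2$, which is Tsirelson's bound
\cite{Tsirelson}. The case $e=1$ is the Popescu--Rohrlich box \cite{PR}.

As with any noisy resource, one asks whether many weak copies can be turned into
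a strong one. The allowed operations are the wirings, in which each party uses
the outputs of some copies to choose the next copy and its input. Wirings do
increase the winning probability of certain boxes \cite{BS,FWW}. For isotropic
boxes no improvement has ever been found. The question of whether one exists
goes back to \cite{DW,Short}, and the negative answer is conjectured in
\cite{LVN}. Beigi and Gohari \cite{BG} proved the conjecture for
$e\geq1/\sqrt2$. To the best of our knowledge, the range $1/2<e<1/\sqrt2$ has
remained open. Apart from its upper endpoint, this range contains all the
nonlocal isotropic boxes that can exist in quantum mechanics.

In this work we prove the conjecture. A box is a stochastic tensor of order
three, and a wiring of $n$ copies is an $n$-linear map evaluated on the
diagonal. Fasino and Tudisco \cite{FT} study quadratic maps of this kind through
higher-order ergodicity coefficients. These are best Lipschitz constants, and
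they can be estimated by changing one argument at a time. Our bounds for
wirings can be stated in similar terms. When noise is measured on a logarithmic scale, the coefficient of every
wiring turns out to be at most one, for every $n$. Since no wiring can improve
the last local box $\Iso_{1/2}$, none can improve the boxes that follow it.

The paper is organized as follows. Section~\ref{sec:notation} fixes the notation
and Section~\ref{sec:boxes} reviews wirings and isotropic boxes. In
Section~\ref{sec:coeff} we recall ergodicity coefficients and represent wirings
by tensor powers of operators, whose coefficients are estimated in
Section~\ref{sec:powers}. Section~\ref{sec:main} contains the main results,
Theorems~\ref{thm:main} and~\ref{thm:cone}. Section~\ref{sec:previous} compares
them with the literature, and Section~\ref{sec:examples} gives some
applications.

\section{Notation}\label{sec:notation}

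Hilbert spaces are complex and finite dimensional, inner products are conjugate
linear in the first argument, and $\|\cdot\|$ denotes both the norm of a vector
and the induced operator norm. The identity operator is $I$.

A \emph{box} is a nonnegative array $\TP(ab|xy)$ over finite alphabets such that
$\sum_{a,b}\TP(ab|xy)=1$, the marginal of $a$ does not depend on $y$, and the
marginal of $b$ does not depend on $x$. Thus $\TP$ is a stochastic tensor with
modes $(a,b)$, $x$ and $y$. A box is \emph{local} if it is a convex combination
of deterministic boxes, in which $a$ is a function of $x$ and $b$ is a function
of $y$.

A box is \emph{binary} if $a,b,x,y\in\{0,1\}$. Its correlator matrix $C$ and its
CHSH value $S$ are
\[
 C_{xy}=\sum_{a,b}(-1)^{a+b}\TP(ab|xy),\qquad
 S(\TP)=\operatorname{tr}(CH),\qquad
 H=\begin{bmatrix}1&1\\1&-1\end{bmatrix}.
\]
A binary box is \emph{unbiased} if its marginals are uniform, and it is then
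determined by $C$. We use Fine's theorem \cite{Fine}: a binary box is local if
and only if $\sum_{x,y}M_{xy}C_{xy}\leq2$ for each of the eight $2\times2$ sign
matrices $M$ with an odd number of entries equal to $-1$.

\section{Wirings of nonlocal boxes}\label{sec:boxes}

We use the standard general notion of wiring \cite{Allcock,BG}. In a
\emph{deterministic wiring} $W$ of $n$ copies, Alice has a decision tree for
each of her external inputs $x$. An internal node names a copy $i$ and the input
to be given to it, and has one child for each possible output. Every copy occurs
exactly once on each path from the root to a leaf. This is no restriction, as
unused copies can be queried at the end and ignored. Each leaf carries an
external output. Bob has his own trees, and his order of use need not agree with
Alice's.

A leaf $\ell$ of Alice records an input $x_i^\ell$ and an output $a_i^\ell$ for
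every copy, and a leaf $m$ of Bob records $y_i^m$ and $b_i^m$. Let
$\mathcal L_{a|x}$ be the set of leaves with external output $a$ in Alice's tree
for $x$, and define $\mathcal M_{b|y}$ in the same way for Bob. The resulting
box is
\begin{equation}\label{eq:wiring}
 W(\TP)(ab|xy)=\sum_{\ell\in\mathcal L_{a|x}}\ \sum_{m\in\mathcal M_{b|y}}\
 \prod_{i=1}^n\TP(a_i^\ell b_i^m|x_i^\ell y_i^m).
\end{equation}
The external alphabets may differ from those of $\TP$. A \emph{wiring} is a
convex combination of deterministic wirings, which accounts for both private and
shared randomness.

If $\TP$ is local then so is $W(\TP)$. Indeed, write each factor of
\eqref{eq:wiring} as a mixture of deterministic boxes. For every choice of $n$
deterministic boxes, exactly one leaf of each tree is reached.

\subsection{Isotropic boxes}

Let $\F$ be the field with $q$ elements, let $d\geq1$, and put
\[
 N=q^d,\qquad \theta=N^{-1/2}.
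\]
Consider boxes with inputs $x,y\in\F^d$ and outputs $a,b\in\F$. Let
$\omega(\TP)$ be the probability that $a+b=x\cdot y$ when the inputs are
uniform, and define the \emph{bias}
$\beta(\TP)=(q\,\omega(\TP)-1)/(q-1)$. If $\chi$ ranges over the nontrivial
additive characters of $\F$, then
\begin{equation}\label{eq:bias}
 \beta(\TP)=\frac1{q-1}\sum_{\chi}\frac1{N^2}\sum_{x,y}\overline{\chi(x\cdot y)}
 \sum_{a,b}\chi(a)\chi(b)\,\TP(ab|xy).
\end{equation}
We use this formula to extend $\beta$ linearly to all complex arrays. The
\emph{isotropic box} with bias $e\in[-1/(q-1),1]$ is
\begin{equation}\label{eq:iso}
 \Iso_e(ab|xy)=\frac1{q^2}\Big(1+e\sum_\chi\chi(x\cdot y-a-b)\Big).
\end{equation}
For $e\geq0$, its outputs are a uniform solution of $a+b=x\cdot y$ with
probability $e$, and are independent and uniform otherwise.

Let $e_c\geq0$ be the largest bias of a local box. The case discussed in the
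introduction is $q=2$, $d=1$, where $\beta=S/4$, $e_c=1/2$ and
$\theta=1/\sqrt2$. The next lemma is a known symmetrization argument; see
\cite{MAG} for the binary case and \cite{BavShor} for finite fields.

\begin{lemma}\label{lem:twirl}
Every box $\TP$ with these alphabets can be turned into $\Iso_{\beta(\TP)}$ by a
wiring of one copy. In particular, $\Iso_{e_c}$ is local.
\end{lemma}

\begin{proof}
The parties share independent uniform $r,s\in\F^d$, $t\in\F$ and
$\mu\in\F\setminus\{0\}$. They insert $x'=\mu(x+r)$ and $y'=y+s$, receive $a'$
and $b'$, and return
\[
 a=a'/\mu-x\cdot s-r\cdot s+t,\qquad b=b'/\mu-r\cdot y-t .
\]
Then $a+b-x\cdot y=(a'+b'-x'\cdot y')/\mu$. The pair $(x',y')$ is uniform and
independent of $\mu$. Hence this difference is zero with probability
$\omega(\TP)$, and is otherwise uniform on the nonzero elements. Because of $t$,
the output $a$ is uniform and independent of the difference. This is the law
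\eqref{eq:iso} with $e=\beta(\TP)$.
\end{proof}

\section{Coefficients of ergodicity}\label{sec:coeff}

An ergodicity coefficient of a map is its best Lipschitz constant in a chosen
metric. For a stochastic matrix and a metric given by a norm, it is the norm of
the matrix on the vectors with zero sum \cite{IS}. For a stochastic tensor,
Fasino and Tudisco \cite{FT} introduce coefficients $\Tau_L$ and $\Tau_R$ that
measure the dependence of the associated bilinear map on each of its arguments.
They show that the quadratic map has a coefficient $\Tau\leq\Tau_L+\Tau_R$ in
the $1$-norm, and derive perturbation bounds from it.

Applied directly to \eqref{eq:wiring}, this reasoning gives a sum of $n$ terms,
which is of no use when $n$ is unbounded. We first pass to a representation in
which the contributions of different sets of copies are orthogonal.

\subsection{Frames}

A \emph{frame} consists of a Hilbert space $\HH$, a unit vector $\psi\in\HH$,
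and vectors $u_{a|x},v_{b|y}\in\HH$ with the following property. For each $x$
the vectors $u_{a|x}$ are pairwise orthogonal and sum to $\psi$, and for each
$y$ the same holds for the vectors $v_{b|y}$. Write $\HH=\C\psi\oplus\KK$. For
an operator $D$ on $\KK$ define
\[
 \TP_D(ab|xy)=\ip{u_{a|x}}{(1\oplus D)\,v_{b|y}},\qquad
 \Gamma_n(D)=(1\oplus D)^{\otimes n}.
\]
Here $\psi$ plays the role of a stationary vector, and $\|D\|$ that of the
$2$-norm ergodicity coefficient of $1\oplus D$.

The next lemma is in essence the argument by which the first level of the
semidefinite hierarchy for quantum correlations is closed under wirings
\cite{NW}. What matters for us is that the new frame does not depend on $D$.

\begin{lemma}\label{lem:frame}
Given a frame and a deterministic wiring $W$ of $n$ copies, there is a frame
$(\HH^{\otimes n},\psi^{\otimes n},U_{a|x},V_{b|y})$ such that, for every $D$,
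\[
 W(\TP_D)(ab|xy)=\ip{U_{a|x}}{\Gamma_n(D)\,V_{b|y}} .
\]
\end{lemma}

\begin{proof}
For a leaf $\ell$ of Alice let $u_\ell=\bigotimes_{i=1}^n u_{a_i^\ell|x_i^\ell}$,
with the factors arranged by the index of the copy. Two distinct leaves of the
same tree separate at a node that queries some copy $i$. They have the same
input and different outputs at that copy, so their $i$-th factors are
orthogonal. Hence the vectors $u_\ell$ of one tree are pairwise orthogonal.

By induction from the leaves, the sum of the $u_\ell$ below a node is the tensor
product with factor $u_{a_i|x_i}$ at each copy already queried and factor $\psi$
at the others. At the root this sum is $\psi^{\otimes n}$.

Set $U_{a|x}=\sum_{\ell\in\mathcal L_{a|x}}u_\ell$, and define $v_m$ and
$V_{b|y}$ in the same way for Bob. These vectors form a frame. Finally, the
product in \eqref{eq:wiring} equals $\ip{u_\ell}{\Gamma_n(D)v_m}$.
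\end{proof}

We also need a form of Tsirelson's inequality \cite{Tsirelson}, whose version
over finite fields is due to Bavarian and Shor \cite{BavShor}. For nontrivial
$\chi$, the $N\times N$ matrix with entries $\theta\,\overline{\chi(x\cdot y)}$
is unitary. By the Cauchy--Schwarz inequality, any vectors $f_x,g_y$ therefore
satisfy
\begin{equation}\label{eq:unitary}
 \Big|\frac1{N^2}\sum_{x,y}\overline{\chi(x\cdot y)}\,\ip{f_x}{g_y}\Big|
 \leq\theta\,\Big(\frac1N\sum_x\|f_x\|^2\Big)^{1/2}
 \Big(\frac1N\sum_y\|g_y\|^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\TP_D$ and $\TP_L$ be boxes in the same frame, and let $W$ be a wiring of
$n$ copies with external inputs in $\F^d$ and external outputs in $\F$. For
every real $\lambda$,
\[
 \big|\beta(W(\TP_D))-\lambda\,\beta(W(\TP_L))\big|
 \leq\theta\,\|\Gamma_n(D)-\lambda\Gamma_n(L)\| .
\]
\end{lemma}

\begin{proof}
By convexity we may assume that $W$ is deterministic. Let
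$R=\Gamma_n(D)-\lambda\Gamma_n(L)$. By Lemma~\ref{lem:frame}, we have to bound
the bias of the array $\ip{U_{a|x}}{RV_{b|y}}$. Fix $\chi$ and put
\[
 f_x=\sum_a\overline{\chi(a)}\,U_{a|x},\qquad g_y=R\sum_b\chi(b)\,V_{b|y}.
\]
The frame property gives $\|f_x\|=1$ and $\|g_y\|\leq\|R\|$. The innermost sum
in \eqref{eq:bias} is $\ip{f_x}{g_y}$, so the claim follows from
\eqref{eq:unitary}.
\end{proof}

\section{Ergodicity coefficients for tensor powers}\label{sec:powers}

The space $\HH^{\otimes n}$ is the orthogonal sum, over $J\subseteq\{1,\dots,n\}$,
of the subspaces with factor $\KK$ in the positions of $J$ and factor $\C\psi$
elsewhere. On the subspace indexed by $J$, the operator $\Gamma_n(D)$ acts as
$D^{\otimes|J|}$. This is the decomposition by degree that is familiar from the
study of noise operators \cite{OD}. It gives
\begin{equation}\label{eq:blocks}
 \|\Gamma_n(D)-\lambda\Gamma_n(L)\|
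 =\max_{0\leq k\leq n}\|D^{\otimes k}-\lambda L^{\otimes k}\|,
\end{equation}
where $D^{\otimes0}=1$ and we assume $\KK\neq\{0\}$. For $0<r<1$ define the
higher-order ergodicity coefficient
\[
 \Tau(r)=\sup_{n\geq1}\ \sup_{\substack{D\neq L\\ \|D\|,\|L\|\leq r}}
 \frac{\|\Gamma_n(D)-\Gamma_n(L)\|}{\|D-L\|}.
\]

\begin{theorem}\label{thm:tau}
We have $\Tau(r)=\max_{k\geq1}kr^{k-1}\leq1/(1-r)$.
\end{theorem}

\begin{proof}
Changing one factor at a time gives
$\|D^{\otimes k}-L^{\otimes k}\|\leq kr^{k-1}\|D-L\|$. The constant is approached
by $D=rI$ and $L=r'I$ as $r'\uparrow r$. The formula now follows from
\eqref{eq:blocks}, and the last bound from
$kr^{k-1}\leq1+r+\dots+r^{k-1}$.
\end{proof}

This coefficient is independent of $n$, but it exceeds one for $r>1/2$, so it
cannot exclude a small gain. The next result removes the loss. It is an operator
analogue of Doeblin's minorization: if $L$ has weight $\lambda$ in $D$, then
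$\Gamma_n(L)$ still has weight $\lambda$, rather than $\lambda^n$, in
$\Gamma_n(D)$.

\begin{theorem}\label{thm:doeblin}
Let $L$ be an operator on $\KK$ such that
\begin{equation}\label{eq:cond}
 \|L\|+\|L\|\,\|I-L\|\leq1 .
\end{equation}
Let $0\leq\lambda\leq1$ and $D=\lambda L+(1-\lambda)I$. Then, for every $n$,
\[
 \|\Gamma_n(D)-\lambda\Gamma_n(L)\|\leq1-\lambda .
\]
Condition \eqref{eq:cond} holds for $L=sI$ whenever $0\leq s\leq1$.
\end{theorem}

\begin{proof}
The case $\lambda=1$ is trivial. For $\lambda<1$ let
$R_k=(D^{\otimes k}-\lambda L^{\otimes k})/(1-\lambda)$. By \eqref{eq:blocks} it
suffices to prove $\|R_k\|\leq1$ for all $k$. We have $R_0=1$ and $R_1=I$. Since
$D-L=(1-\lambda)(I-L)$, changing the last factor gives
\[
 R_{k+1}=R_k\otimes D+\lambda\,L^{\otimes k}\otimes(I-L).
\]
Condition \eqref{eq:cond} implies $\|L\|\leq1$. Thus, if $k\geq1$ and
$\|R_k\|\leq1$, then
\[
 \|R_{k+1}\|\leq\|D\|+\lambda\|L\|\,\|I-L\|
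 \leq1-\lambda+\lambda\big(\|L\|+\|L\|\,\|I-L\|\big)\leq1 .
\]
The first claim follows by induction. For $L=sI$, the left hand side of
\eqref{eq:cond} is $s(2-s)\leq1$.
\end{proof}

\section{Non-distillability}\label{sec:main}

We begin by placing the isotropic boxes in a frame. Let $\KK$ have an
orthonormal basis $\xi_{\chi,x}$, indexed by the nontrivial characters $\chi$
and by $x\in\F^d$. Define the unit vectors
$\eta_{\chi,y}=\theta\sum_x\chi(x\cdot y)\,\xi_{\chi,x}$, and set
\begin{equation}\label{eq:isoframe}
 u_{a|x}=\frac1q\Big(\psi+\sum_\chi\chi(a)\,\xi_{\chi,x}\Big),\qquad
 v_{b|y}=\frac1q\Big(\psi+\sum_\chi\overline{\chi(b)}\,\eta_{\chi,y}\Big).
\end{equation}
The orthogonality relations for characters show that this is a frame. Since
$\ip{\xi_{\chi,x}}{\eta_{\chi,y}}=\theta\chi(x\cdot y)$ and different characters
give orthogonal vectors, we have
\[
 \TP_{zI}=\Iso_{\theta z}\qquad(0\leq z\leq1).
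\]

Let $W$ be a wiring whose external alphabets are those of $\Iso_e$, and let
\[
 G_W(z)=\theta^{-1}\beta\big(W(\Iso_{\theta z})\big),\qquad 0\leq z\leq1 .
\]
We regard $1-z$ as the noise level of the box and $1-G_W(z)$ as the noise level
after wiring. The next theorem says that, on a logarithmic scale, the one-sided
Lipschitz constant of this transformation is at most one.

\begin{theorem}\label{thm:log}
For every wiring $W$ and all $0\leq s<t\leq1$,
\[
 1-G_W(t)\geq\frac{1-t}{1-s}\,\big(1-G_W(s)\big).
\]
\end{theorem}

\begin{proof}
Let $\lambda=(1-t)/(1-s)$, so that $t=\lambda s+1-\lambda$.
Lemma~\ref{lem:transfer} and Theorem~\ref{thm:doeblin}, with $L=sI$ and $D=tI$,
give $G_W(t)-\lambda G_W(s)\leq1-\lambda$. This is the claim.
\end{proof}

This will settle the range $e\leq\theta$. For larger $e$ we use the following
published result. The \emph{maximal correlation} $\rho(\TP)$ is the least
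$\rho\geq0$ such that
$|\operatorname{Cov}(f(a),g(b))|^2\leq\rho^2\operatorname{Var}f(a)\operatorname{Var}g(b)$
under $\TP(\cdot\,\cdot|xy)$, for all inputs $x,y$ and all real functions $f,g$.
As $\rho(\TP)$ is a maximum of norms of real matrices, the same inequality then
holds for complex functions.

\begin{theorem}[\cite{BG}]\label{thm:BG}
For every box $\TP$ and every deterministic wiring $W$ of any number of copies,
$\rho(W(\TP))\leq\rho(\TP)$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, $d\geq1$ and $e_c\leq e\leq1$. Every wiring $W$ of any
number of copies of $\Iso_e$ satisfies
\[
 \beta(W(\Iso_e))\leq e .
\]
In particular, for $q=2$, $d=1$ and $1/2\leq e<e'\leq1$, the box $\Iso_{e'}$ can
be neither produced nor approximated arbitrarily well by wiring copies of
$\Iso_e$, even with shared randomness.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:twirl} the box $\Iso_{e_c}$ is local. Hence so is
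$W(\Iso_{e_c})$, and its bias is at most $e_c$. This proves the claim for
$e=e_c$.

Suppose that $e_c<e\leq\theta$, and put $s=e_c/\theta$ and $t=e/\theta$. We have
just seen that $G_W(s)\leq s$. Theorem~\ref{thm:log} then gives
$1-G_W(t)\geq1-t$, that is, $\beta(W(\Iso_e))\leq e$.

Finally, suppose that $e>\theta$. Here we follow \cite{BG}. By convexity we may
assume that $W$ is deterministic. The description after \eqref{eq:iso} shows
that $\rho(\Iso_e)\leq e$, so $\rho(W(\Iso_e))\leq e$ by Theorem~\ref{thm:BG}.
Fix $\chi$, and let $m_x$ and $n_y$ be the means of $\chi(a)$ and $\chi(b)$
under $W(\Iso_e)$. The mean of $\chi(a)\chi(b)$ is $m_xn_y+c_{xy}$, where
\[
 |c_{xy}|\leq e\sqrt{1-|m_x|^2}\,\sqrt{1-|n_y|^2}.
\]
Let $\mu^2$ and $\nu^2$ be the averages of $|m_x|^2$ and $|n_y|^2$. By
\eqref{eq:unitary} and Jensen's inequality, the term of \eqref{eq:bias} indexed
by $\chi$ has modulus at most
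\[
 \theta\mu\nu+e\sqrt{1-\mu^2}\,\sqrt{1-\nu^2}\leq e .
\]
Averaging over $\chi$ completes the proof of the inequality. The last claim
follows because $\beta$ is continuous and $\beta(\Iso_{e'})=e'$.
\end{proof}

Note that the proof does not require the value of $e_c$, which is not known for
general $q$.

\subsection{An open set of non-distillable boxes}

Theorem~\ref{thm:doeblin} is not restricted to scalar operators. It shows that,
in the binary case, exact non-distillability persists under small perturbations
of all four correlators.

\begin{theorem}\label{thm:cone}
Let $\TP$ be an unbiased binary box with correlator matrix $C$ and
$S(\TP)=4e$, where $1/2<e<1/\sqrt2$. Put
$\lambda=(1-\sqrt2\,e)/(1-1/\sqrt2)\in(0,1)$. If
\[
 \|C-eH\|\leq\lambda/25,
\]
then $S(W(\TP))\leq S(\TP)$ for every wiring $W$ of any number of copies.
\end{theorem}

\begin{proof}
Use the frame \eqref{eq:isoframe} with $q=2$ and $d=1$. For a real $2\times2$
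matrix $D$, the array $\TP_D$ has uniform marginals and correlator matrix
$DH/\sqrt2$. The matrix $H/\sqrt2$ is orthogonal and is its own inverse.

Let $E=(C-eH)/\lambda$, so that $\|E\|\leq1/25$ and $\operatorname{tr}(EH)=0$.
Define
\[
 L=\frac{I+EH}{\sqrt2},\qquad D=\lambda L+(1-\lambda)I .
\]
Then $D=\sqrt2\,eI+\lambda EH/\sqrt2=CH/\sqrt2$, and hence $\TP=\TP_D$.
Moreover,
\[
 \|L\|\,(1+\|I-L\|)\leq\Big(\frac1{\sqrt2}+\frac1{25}\Big)
 \Big(2-\frac1{\sqrt2}+\frac1{25}\Big)<0.7472\cdot1.3329<1,
\]
so \eqref{eq:cond} holds.

The correlator matrix of $\TP_L$ is $H/2+E$. Its entries have modulus at most
$1/2+1/25$, so $\TP_L$ is a box. The two expressions in Fine's theorem with
$M=\pm H$ are equal to $\pm2$. The other six sign matrices are orthogonal to $H$
for the trace inner product, so they give at most $4/25$. Thus $\TP_L$ is local,
and $S(W(\TP_L))\leq2$.

Since $S=4\beta$ and $\theta=1/\sqrt2$, Lemma~\ref{lem:transfer} and
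Theorem~\ref{thm:doeblin} give
\[
 S(W(\TP))\leq2\lambda+2\sqrt2\,(1-\lambda)=4e . \qedhere
\]
\end{proof}

\subsection{A perturbation result}

For boxes with arbitrary marginals we obtain a counterpart of the perturbation
bound of \cite{FT}.

\begin{theorem}\label{thm:pert}
Let $\TP_D$ and $\TP_L$ be boxes in the same frame, with
$\|D\|,\|L\|\leq r<1$. For every wiring $W$ with binary external alphabets,
\[
 |S(W(\TP_D))-S(W(\TP_L))|\leq2\sqrt2\,\Tau(r)\,\|D-L\|
 \leq\frac{2\sqrt2\,\|D-L\|}{1-r}.
\]
In particular, if $\TP_L$ is local then
$S(W(\TP_D))\leq2+2\sqrt2\,\Tau(r)\,\|D-L\|$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:transfer} with $\lambda=1$, and then
Theorem~\ref{thm:tau}.
\end{proof}

\section{Comparison with previous works}\label{sec:previous}

Short \cite{Short} proved that two copies of an isotropic box cannot be
distilled. H{\o}yer and Rashid \cite{HR} treated non-adaptive protocols, and
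Forster \cite{Forster} obtained bounds that exclude distillation from up to nine
copies. For an unbounded number of copies in the quantum range, the closest
result is that of Dukaric and Wolf \cite{DW}. They realized boxes by
measurements on mixed entangled states, which bounds the possible gain without
excluding it. They also deduced that there are infinitely many CHSH values which
wirings cannot cross. Their use of a Hilbert space model for a classical
question is a precursor of Section~\ref{sec:coeff}. Theorem~\ref{thm:main} shows
that the gain is zero for every $e\geq1/2$.

Beigi and Gohari \cite{BG} derived from Theorem~\ref{thm:BG} the case
$e\geq1/\sqrt2$ of the conjecture. Their theorem also shows, for every $e$, that
a better isotropic box cannot be obtained \emph{without} shared randomness.

Maximal correlation alone cannot go further, because shared randomness
symmetrizes biased boxes by Lemma~\ref{lem:twirl}. To see this, let
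$1/2<e<1/\sqrt2$ and let $\varepsilon>0$ be small. Consider the binary box in
which the means of $(-1)^a$ for $x=0,1$ are $\sqrt2\,\varepsilon$ and $0$, the
means of $(-1)^b$ are both $\varepsilon$, and the correlation coefficients are
$(-1)^{xy}e$. Its maximal correlation is $e$, while its CHSH value is
\[
 2\sqrt2\,\varepsilon^2+2e\big(1+\sqrt{1-2\varepsilon^2}\big)\sqrt{1-\varepsilon^2}
 =4e+(2\sqrt2-4e)\,\varepsilon^2+O(\varepsilon^4)>4e .
\]
Theorem~\ref{thm:BG} does not prevent a wiring from producing this box from
copies of $\Iso_e$, whereas Theorem~\ref{thm:main} does.

\section{Examples}\label{sec:examples}

\subsection{Closed sets of quantum correlations}

The correlations allowed by a physical theory must form a set that is closed
under wirings \cite{Allcock,LVN}. A continuum of such sets beyond Tsirelson's
bound was found in \cite{BG}. There is also a continuum below it.

\begin{corollary}
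For every $e\in[1/2,1/\sqrt2]$ there is a convex set of quantum boxes that
contains all local boxes, is closed under wirings, and has largest CHSH value
exactly $4e$.
\end{corollary}

\begin{proof}
Take all boxes obtained by wiring finitely many copies of the binary box
$\Iso_e$. Shared randomness makes this set convex and includes the local boxes.
A wiring of wirings is a wiring, as one sees by substituting decision trees into
one another. The set consists of quantum boxes because $\Iso_e$ is quantum and
the quantum set is closed under wirings \cite{Allcock}. Its largest CHSH value
is $4e$ by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Noisy quantum boxes}

Let $\TQ$ be a box, with any finite alphabets, that is obtained from a state
$\psi$ by projective measurements $A_{a|x}$ and $B_{b|y}$. Let $\TQ_0$ be the
product of its marginals, and put $\TQ_t=t\TQ+(1-t)\TQ_0$.

\begin{corollary}
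If $0\leq s<t\leq1$ and $\TQ_s$ is local, then every wiring $W$ with binary
external alphabets satisfies
\[
 S(W(\TQ_t))\leq2\sqrt2-(2\sqrt2-2)\,\frac{1-t}{1-s}.
\]
\end{corollary}

\begin{proof}
The vectors $(A_{a|x}\otimes I)\psi$ and $(I\otimes B_{b|y})\psi$ form a frame in
which $\TP_{tI}=\TQ_t$. Apply Lemma~\ref{lem:transfer} and
Theorem~\ref{thm:doeblin} with $L=sI$ and $\lambda=(1-t)/(1-s)$, and use
$S(W(\TQ_s))\leq2$.
\end{proof}

The choice $s=0$ is always allowed. Hence any fixed amount of this noise keeps
all wirings a fixed distance below Tsirelson's bound.

\subsection{Weakly nonlocal boxes}

Consider a binary box in which $(-1)^a$ and $(-1)^b$ have means
$m_x,n_y\in(-1,1)$. Let $\xi_0,\xi_1$ be an orthonormal basis of $\KK=\C^2$, put
\[
 u_{a|x}=\tfrac12\Big((1+(-1)^am_x)\,\psi+(-1)^a\sqrt{1-m_x^2}\ \xi_x\Big),
\]
and define $v_{b|y}$ in the same way from $n_y$ and $\xi_y$. This is a frame,
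and the box equals $\TP_D$, where $D$ is the matrix of correlation coefficients
\[
 D_{xy}=\frac{C_{xy}-m_xn_y}{\sqrt{1-m_x^2}\,\sqrt{1-n_y^2}} .
\]
Suppose that a local box has a matrix of correlation coefficients with norm less
than one. By Theorem~\ref{thm:pert}, along boxes with the same marginals, the
distillable CHSH violation tends to zero at least linearly as this local box is
approached.

Some condition of this kind is needed. The boxes distilled by Forster, Winkler
and Wolf \cite{FWW} include unbiased ones with correlators $1,1,1,1-2\varepsilon$.
Their violation $2\varepsilon$ can be raised almost to $1$, however small
$\varepsilon>0$ is. For these boxes $\|D\|>1$.

\section{Conclusions}

We have shown that wirings never improve a nonlocal isotropic box, which
completes the proof of the non-distillability conjecture. The new range follows
from an ergodicity coefficient that is at most one for every number of copies,
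together with the fact that local boxes stay local. The same estimate gives an
open set of non-distillable unbiased boxes and applies over all finite fields.

Two questions are left open. We do not know whether Theorem~\ref{thm:cone}
extends to a neighborhood that includes biased marginals. Also, our estimates
for tensor powers require $\|D\|\leq1$. They therefore do not decide whether
isotropic boxes slightly beyond Tsirelson's bound make communication complexity
trivial \cite{Brassard,SWH}.

\end{document}
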